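# Divergence of the heat conductivity of deterministic Fermi-Pasta-Ulam rings with bounded spring stiffness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Green-Kubo heat conductivity of a ring of $N$ anharmonic oscillators at zero total momentum. The potential is any confining one whose second derivative is bounded and stays positive at large strain, for example the Fermi-Pasta-Ulam (FPU) potential continued quadratically beyond an arbitrarily large strain. We prove that, at every temperature and pressure, the maximum of the Green-Kubo integral over times up to $t_N$ tends to infinity whenever $t_N/N\to\infty$, however slowly. No noise, kinetic limit or ergodic hypothesis is used. Long waves make the integral diverge unless unknown conserved quantities cancel their energy flux, and we show that such a cancellation would itself produce a persistent current on the ring.

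&nbsp;

The numerical experiment of Fermi, Pasta and Ulam [1] showed that a nonlinear force does not by itself make a chain of oscillators behave as statistical mechanics expects. Seventy years later, the ergodic properties of a long anharmonic chain at positive temperature are still unknown, and this has held back the theory of its transport.

Heat conduction is the best known example. Lepri, Livi and Politi [2] found numerically that the conductivity of the FPU-$\beta$ chain grows with its length. Fillipov, Hu, Li and Zeltser [3] observed in the same system a persistent large-scale structure with period proportional to $N$, and attributed the failure of the Fourier law to long waves; see also [4]. Hydrodynamic theories now predict power laws [5,6], which have been tested in large simulations [7,8]. Proofs exist for two substitutes of the true dynamics: the harmonic chain with conservative noise [9] and the linearized phonon Boltzmann equation [10].

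For the Hamiltonian chain, the divergence found in [11] comes from the motion of the centre of mass and disappears at fixed total momentum [5]. The closest work to ours is that of Prosen [12], Medenjak, De Nardis and Yoshimura [13], and Doyon [14], who project the current on quadratic conserved quantities. A finite speed of propagation then gives a positive but finite lower bound. An infinite bound requires further hypotheses on dynamical three-point functions [14].

The difficulty is that nobody can exclude conserved quantities other than length, momentum and energy. They could spread the sound over a continuum of velocities, and they could carry an energy flux that cancels the flux of the sound.

In this paper we prove divergence on a ring without excluding them. The equations of motion for the elongations $r_x$ and momenta $p_x$, $x\in\mathbb Z_N$, are
$$
\dot r_x=p_{x+1}-p_x,\qquad \dot p_x=V'(r_x)-V'(r_{x-1}). \tag{1}
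$$
We assume only that
$$
V\in C^2,\qquad \sup|V''|<\infty,\qquad \liminf_{|r|\to\infty}V''(r)>0 . \tag{2}
$$
The potential need not be convex, even or nearly harmonic. An example is $r^2/2+\beta r^4/4$ for $|r|\le r_*$, continued by its second-order Taylor polynomials, with any $\beta>0$ and any $r_*$.

Brackets denote the product Gibbs measure with one-site density proportional to $\exp[-(p^2/2+V(r)+\Pi r)/T]$, where $T>0$ and the pressure $\Pi$ is arbitrary. The force $F_x=V'(r_x)+\Pi$ has mean zero and variance $T\langle V''\rangle$. Define
$$
j_x=-\tfrac12(p_x+p_{x+1})F_x,\qquad J=\sum_xj_x,\qquad J^\circ=J+\frac1N\sum_xp_x\sum_yF_y . \tag{3}
$$
Then $J^\circ$ is the usual energy current in the frame of the centre of mass. The motion in that frame is independent of the total momentum, so $J^\circ(t)$ has the law of the current at zero total momentum. Reversing the momenta in that frame shows that $J^\circ$ is orthogonal to every function of the total length, momentum and energy.

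The conductivity of the ring is
$$
\kappa_N(t)=\frac1{NT^2}\int_0^t\Big(1-\frac{t'}t\Big)\langle J^\circ(t')J^\circ(0)\rangle\,dt'
=\frac1{2NT^2t}\Big\langle\Big(\int_0^tJ^\circ\,dt'\Big)^2\Big\rangle . \tag{4}
$$
Put $\kappa_N^*(t)=\sup_{0<t'\le t}\kappa_N(t')$. Since (4) is an average of sharply truncated Green-Kubo integrals, a lower bound on $\kappa_N^*$ also bounds their maximum. Finally, let
$$
c^2=\langle V''\rangle,\qquad c_0^2=\frac{T}{\operatorname{Var}r},\qquad \kappa_0=\frac{c_0^2}{32\pi^2c}.
$$

Our main result is the following. *Under assumption (2), for all integers $m,\tau\ge1$,*
$$
\liminf_{N\to\infty}\Big[\kappa_N^*(N/c)+\frac{2m}{\tau}\,\kappa_N(\tau N/c)\Big]\ \ge\ \kappa_0\ln(m+1). \tag{5}
$$
*Taking $m=\tau$ gives $\liminf_N\kappa_N^*(\tau N/c)\ge\frac13\kappa_0\ln(\tau+1)$, and therefore*
$$
\kappa_N^*(t_N)\to\infty\qquad\text{whenever}\qquad t_N/N\to\infty . \tag{6}
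$$

Simulations usually stop the integral at a fixed multiple of $N$, although longer times are also used [8]. For a normal conductor the limit $N\to\infty$ should be the same finite number for every multiple. Inequality (5) rules this out.

The proof first describes the long waves of all conserved quantities, known or not. It then shows that their coupling to the current is the same at every wave number, including zero.

We start with the speed of propagation. Write $z_x=(r_x,p_x)$, let $U_t$ be the time evolution of observables, and use the scalar product $(f,g)=\langle\bar fg\rangle$ with norm $\|\cdot\|$. A *local observable* $a$ is a $C^1$ function of finitely many $z_x$ with zero mean and polynomially bounded gradient. Its translates are $a_x=S^xa$.

Let $w_x>0$ be weights whose neighbouring values differ by a factor at most $e$. In the norm $(\sum w_x^2|z_x|^2)^{1/2}$, the right side of (1) has Lipschitz constant at most
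$$
v=(1+e)\max(1,\sup|V''|).
$$
Two solutions therefore separate by a factor at most $e^{v|t|}$.

The choice $w_x=e^{-|x|}$ defines the flow of the infinite chain for almost every configuration. It also covers periodic configurations, where it gives the flow of the ring. A configuration and the periodic repetition of its $N$ central sites are at distance $O(e^{-N/2})$ in every $L^q$, $q<\infty$. Hence the infinite chain inherits the invariance of the Gibbs measure from the rings, and by Hölder's inequality
$$
\|U_t^{\rm ring}a-U_ta\|\le C_a\,e^{v|t|-N/2}. \tag{7}
$$
The separation bound for the weights $1/w_x$ gives by duality, on the ring or on the line,
$$
\sum_xw_x^2\|\nabla_xU_ta\|^2\le e^{2v|t|}\sum_xw_x^2\|\nabla_xa\|^2 . \tag{8}
$$

By (2), the one-site measure is a bounded perturbation of a uniformly log-concave one. Its products therefore satisfy the Poincaré inequality $\operatorname{Var}f\le C\sum_x\|\nabla_xf\|^2$, with $C$ independent of the number of sites [15]. Let $E_R$ be the conditional expectation given the sites $|x|\le R$. Applying this inequality to the other sites, and (8) with $w_x=e^{|x|}$, we obtain a light cone of the familiar kind [16]:
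$$
\|U_ta-E_RU_ta\|\le C_a\,e^{v|t|-R}. \tag{9}
$$

We next construct the long waves of the infinite chain. The Hilbert space of conserved quantities and the linearized Euler equations on it are ideas from [17,18]. We need a strong form of these equations, which we derive from (8).

Let $D\ge0$ be the self-adjoint operator of the closed form
$$
\mathcal E(f)=\sum_xe^{2x}\|\nabla_xf\|^2 .
$$
Its kernel consists of the constants. It commutes with each $E_R$, and $E_Rf\to f$ in the form norm. Local observables are thus dense in the mean-zero part of the form domain, and (8) extends to $\mathcal E(U_tf)\le e^{2v|t|}\mathcal E(f)$ on that domain.

Let $P_x$ be the spectral projection of $D$ on $[e^{2x},e^{2x+2})$. Since $\mathcal E(Sf)=e^2\mathcal E(f)$, we have $SP_x=P_{x+1}S$, so $\frac12\ln D$ acts as a position operator. Moreover $\|P_xf\|\le e^{-x}\mathcal E(f)^{1/2}$ and $\mathcal E(P_yf)^{1/2}\le e^{y+1}\|f\|$. It follows that
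$$
\|P_xU_tP_y\|\le e^{1+v|t|-|x-y|} \tag{10}
$$
for $x\ge y$, and by taking adjoints for all $x,y$.

Let $\mathcal H$ be the range of $P_0$. For mean-zero $f$ with $\sum_x\|P_xf\|<\infty$, put
$$
f[k]=\sum_xe^{ikx}S^{-x}P_xf\in\mathcal H,\qquad [f]=f[0].
$$
The orthogonality of the $P_x$ gives
$$
(Sf)[k]=e^{ik}f[k],\qquad \sum_ye^{iky}(S^yg,f)=(g[k],f[k]). \tag{11}
$$

If $f$ has mean zero and depends only on the sites $|x|\le R$, the Poincaré inequality gives $P_xf=0$ below some index $x_R$. Thus $a[k]$ is smooth in $k$ for local $a$, and $\|[f]\|\le C_R\,\mathcal E(f)^{1/2}$.

The vectors $[a]$ with $a$ local are dense in $\mathcal H$. Indeed, if $h\in\mathcal H$, then $E_Rh\in\mathcal H$ tends to $h$. Each $E_Rh$ is in turn a limit, in the form norm, of local observables on the same sites.

By (10), $(U_tf)[k]=G_t(k)f[k]$, where
$$
G_t(k)=\sum_xe^{ikx}S^{-x}P_xU_tP_0 .
$$
These operators are smooth in $k$ in operator norm, uniformly for bounded $t$. By (11) they form a unitary group on $\mathcal H$ for each $k$. Let $\mathcal Q$ be the subspace fixed by all $G_t(0)$, and let $\mathbb P$ project on it. This is the space of conserved quantities, and its dimension may be infinite. Define
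$$
B_t=i\,\partial_kG_t(k)\big|_{k=0},\qquad A=\mathbb PB_1\big|_{\mathcal Q}.
$$
The velocity operator $A$ is bounded. Differentiating the unitarity relation for $G_1(k)$ shows that it is self-adjoint. We claim that for $q\in\mathcal Q$ and $t\ge0$,
$$
G_t(k)q\to e^{-i\varphi A}q\qquad\text{as }k\to0,\ kt\to\varphi . \tag{12}
$$

The group law gives $B_{t+t'}q=B_tq+G_t(0)B_{t'}q$. For integer $l$, therefore,
$$
\frac{B_lq}{l}=\frac1l\sum_{h=0}^{l-1}G_h(0)B_1q,
$$
which converges by von Neumann's ergodic theorem. The limit lies in $\mathcal Q$, because $(G_t(0)-1)B_lq=(G_l(0)-1)B_tq$ is bounded in $l$. It has the same projection on $\mathcal Q$ as $B_1q$, so it equals $Aq$.

Since $\|B_l/l\|\le\|B_1\|$, this convergence is uniform on the compact set of vectors $q'=e^{-i\varphi'A}q$ with $|\varphi'|\le|\varphi|+1$. For these vectors,
$$
\|G_l(k)q'-e^{-iklA}q'\|\le|k|\,l\,\varepsilon_l+O_l(k^2),\qquad \varepsilon_l\to0 .
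$$
Summing over $\lfloor t/l\rfloor$ steps gives an error at most $|kt|(\varepsilon_l+O_l(|k|))$. The remaining time, shorter than $l$, contributes $O_l(|k|)$. Letting $k\to0$ and then $l\to\infty$ proves (12).

The mechanical structure of the chain fixes the action of $A$ on two vectors. Write $p$, $F$, $r$ for the local observables $p_0$, $F_0$, $r_0-\langle r_0\rangle$. Equations (1) give
$$
(G_t(k)-1)\,p[k]=(1-e^{-ik})\int_0^tG_{t'}(k)F[k]\,dt',
$$
$$
(G_t(k)-1)\,r[k]=(e^{ik}-1)\int_0^tG_{t'}(k)p[k]\,dt'.
$$
Setting $k=0$ shows that $[p],[r]\in\mathcal Q$. Differentiating at $k=0$ and projecting on $\mathcal Q$, we find
$$
A[p]=-\mathbb P[F],\qquad A[r]=-[p]. \tag{13}
$$

Let $\nu$ be the spectral measure of $A$ in the unit vector $[p]/\sqrt T$. It is the distribution of sound velocities. We have $\|[F]\|^2=Tc^2$ and $\|[r]\|^2=T/c_0^2$. The two relations (13) then give $\nu(|u|>2c)\le\frac14$ and $\nu(|u|<c_0/2)\le\frac14$, so
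$$
\nu\big(c_0/2\le|u|\le2c\big)\ge\tfrac12 . \tag{14}
$$

We now return to the ring. For a fixed integer $n$, put $k=2\pi n/N$ and $\hat a_n=N^{-1/2}\sum_xe^{-ikx}a_x$. For local $a,b$, uniformly in $|t|\le N/(4v)$,
$$
(\hat b_n,U_t\hat a_n)_{\rm ring}=(b[k],G_t(k)a[k])+O(Ne^{-N/12}). \tag{15}
$$
To see this, write both scalar products as sums over the distance $y$, as in (11). Use (7) for $|y|\le N/3$ and (9) for the other terms.

By (12), (14) and (15), the longest momentum wave oscillates with periods proportional to $N$. This is the equilibrium counterpart of the structure seen in [3].

To prove (5), pass to a subsequence of $N$ that realizes the lower limit. We may assume that $\kappa_N^*(N/c)$ is bounded along it, since otherwise there is nothing to prove. From now on "lim" denotes the limit along a fixed free ultrafilter on this subsequence. Bounded sequences of square-integrable ring observables, with scalar product $\lim(f_N,g_N)$ and taken modulo null sequences, form a Hilbert space $\mathcal L$.

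Pairs of waves with opposite wave numbers define vectors of $\mathcal L$:
$$
\Phi_n([a]\otimes[b])=\hat a_n\hat b_{-n}-\langle\hat a_n\hat b_{-n}\rangle .
$$
In the product measure, joint cumulants of $l$ such modes are $O(N^{1-l/2})$, so Wick's rule holds in the limit. If $\sigma$ exchanges the two tensor factors, this gives
$$
(\Phi_{n'}X',\Phi_nX)=\delta_{n',n}(X',X)+\delta_{n',-n}(X',\sigma X). \tag{16}
$$
Thus $\Phi_n$ is well defined and extends to all of $\mathcal H\otimes\mathcal H$. It is isometric for $n\ne0$, and $\|\Phi_0\|\le\sqrt2$. Different values of $|n|$ give orthogonal ranges.

Take times $t_N\ge0$ with $t_N=O(N)$ and $\lim t_N/N=s$. Let $\mathcal U$ be the unitary operator on $\mathcal L$ defined by $U_{t_N}$. With $\Delta=A\otimes1-1\otimes A$, we claim that
$$
\mathcal U\,\Phi_nX=\Phi_n\,e^{-2\pi ins\Delta}X,\qquad X\in\mathcal Q\otimes\mathcal Q . \tag{17}
$$
By splitting $t_N$ into finitely many equal parts, it suffices to treat $t_N\le N/(4v)$.

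Given $q\in\mathcal Q$, choose local $a,a'$ with $[a]$ within $\varepsilon$ of $q$ and $[a']$ within $\varepsilon$ of $e^{-2\pi insA}q$. By (12) and (15),
$$
\lim\|U_{t_N}\hat a_n-\hat a'_n\|\le2\varepsilon .
$$
By stationarity and Wick's rule, the limiting $L^6$ norms of both terms are at most $C(\|q\|+\varepsilon)$, with an absolute constant $C$. Their difference is therefore $O(\varepsilon^{1/4})$ in $L^4$, by interpolation. The same holds for the second factor, with $-n$ in place of $n$. Multiplying the two factors and letting $\varepsilon\to0$ proves (17) for product vectors, and hence for all $X$.

Below, $\Phi_n^*$ denotes the adjoint of the restriction of $\Phi_n$ to $\mathcal Q\otimes\mathcal Q$. By unitarity, (17) implies
$$
\Phi_n^*\,\mathcal U=e^{-2\pi ins\Delta}\,\Phi_n^* . \tag{18}
$$
Pairs with $n\neq0$ dephase unless their velocities agree. Pairs with $n=0$ do not dephase at all on this time scale.

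We come to the central step, the coupling of these pairs to the current. Put
$$
Y_s=\frac1N\int_0^{sN}J(t)\,dt,\qquad Y_s^\circ=\frac1N\int_0^{sN}J^\circ(t)\,dt .
$$
By (4),
$$
\|Y_s^\circ\|^2=2T^2s\,\kappa_N(sN). \tag{19}
$$
The difference $J^\circ-J=\hat p_0\hat F_0$ has norm $Tc$. Hence $\|Y_s\|$ is bounded uniformly in $N$ and in $s\le\theta$, where $\theta=1/c$. We shall show that, for small $s$,
$$
\|\Phi_n^*Y_s-\Phi_0^*Y_s\|\le C|n|\,s^{3/2}. \tag{20}
$$

First take $X=[a]\otimes[b]$ with $a,b$ local. By translation invariance,
$$
\gamma(n):=(Y_s,\Phi_nX)=\lim\sum_{d\in\mathbb Z_N}e^{-2\pi ind/N}g_N(d),\qquad g_N(d)=\langle Y_s\,a_d\,b_0\rangle .
$$
We need two properties of $g_N$.

The first is that $\sum_d|g_N(d)|$ is bounded in $N$. Let
$$
Z_d=N^{-1/2}\sum_x\big(a_{x+d}b_x-\langle a_db_0\rangle\big),
$$
so that $\langle Y_sZ_d\rangle=N^{1/2}g_N(d)$. The covariance of $a_{x+d}b_x$ and $a_{y+d'}b_y$ vanishes unless each of the four supports meets another one and the two products overlap. For given $(x,d)$, this leaves a bounded number of pairs $(y,d')$. The Gram matrix of the $Z_d$ thus has bounded absolute row sums, and so bounded norm. It follows that $N\sum_d|g_N(d)|^2\le C_{a,b}\|Y_s\|^2$, and the Cauchy-Schwarz inequality gives the claim.

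The second is that $g_N(d)$ is exponentially small when the ring distance $|d|$ exceeds $4vsN$. Consider a term $\langle(U_tj_x)\,a_db_0\rangle$ with $t\le sN$. The site $x$ is at distance at least $|d|/2$ from one of the sites $0,d$, say from $0$. Replace $U_tj_x$ by its conditional expectation given the sites within $|d|/2-C$ of $x$. By (9), the error is $O(e^{-vsN})$. After the replacement, $b_0$ is independent of the other two factors and has mean zero, so the term vanishes.

Consequently the measures $\sum_dg_N(d)\delta_{d/N}$ have a weak limit on the circle $\mathbb R/\mathbb Z$. It is supported in $|y|\le4vs$, and its Fourier coefficients are $\gamma(n)$. The same is true when $X$ is a finite sum of such products. By (16) and Bessel's inequality,
$$
\sum_{n\in\mathbb Z}|\gamma(n)|^2\le2\|Y_s\|^2\|X\|^2 .
$$
The limit measure therefore has a density $g$ with $\|g\|_{L^2}\le C\|X\|$, where $C$ no longer depends on the local observables. Hence
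$$
|\gamma(n)-\gamma(0)|\le2\pi|n|\int_{|y|\le4vs}|y|\,|g(y)|\,dy\le C|n|\,s^{3/2}\|X\| .
$$
These vectors $X$ are dense in $\mathcal H\otimes\mathcal H$, which proves (20).

Now define $K=\theta^{-1}\Phi_0^*Y_\theta$, and cut the time interval $[0,\theta N]$ into $l$ equal parts. By (18),
$$
\Phi_n^*Y_\theta=\sum_{h=0}^{l-1}e^{-2\pi in(h\theta/l)\Delta}\,\Phi_n^*Y_{\theta/l}.
$$
For $n=0$ this says that $\Phi_0^*Y_{\theta/l}=\theta K/l$. For other $n$, (20) lets us substitute the same value with a total error $O(l^{-1/2})$. Letting $l\to\infty$, we obtain
$$
\Phi_n^*Y_\theta=\int_0^\theta e^{-2\pi ins\Delta}K\,ds\qquad\text{for every }n. \tag{21}
$$
One tensor $K$ thus describes the energy flux of the waves at all wave numbers.

It remains to remove the motion of the centre of mass. In $\mathcal L$ we have $J^\circ-J=\Phi_0([p]\otimes[F])$. By (13), (16) and (18),
$$
\Phi_n^*\,\mathcal U(J^\circ-J)=-\delta_{n,0}K_0,\qquad K_0=[p]\otimes A[p]+A[p]\otimes[p].
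$$
This holds for every sequence $t_N\in[0,\theta N]$. The scalar products with any fixed $\Phi_nX$ therefore converge uniformly in time, as one sees by choosing the worst $t_N$, and they may be integrated. Writing $K_1=K-K_0$, we get
$$
\Phi_0^*Y^\circ_\theta=\theta K_1,\qquad
\Phi_n^*Y_\theta^\circ=\int_0^\theta e^{-2\pi ins\Delta}(K_0+K_1)\,ds\quad(n\ne0). \tag{22}
$$
Here $K_0$ is the mechanical flux of the sound, velocity times pressure. The tensor $K_1$ is the unknown remainder.

The first relation in (22) shows that this remainder produces a persistent current. By (18), $\Phi_0^*Y^\circ_{\tau\theta}=\tau\theta K_1$. Since $\|\Phi_0\|^2\le2$, equation (19) gives a bound of Mazur's type [19]:
$$
\lim\kappa_N(\tau N/c)\ \ge\ \frac{\tau\,\|K_1\|^2}{4cT^2}. \tag{23}
$$

The second relation shows that, if the remainder is small, many waves contribute already at time $N/c$. Let $W_n=\operatorname{sinc}(\pi n\Delta/c)$, where $\operatorname{sinc}y=\sin y/y$. For $n\ne0$ we have $\|\Phi_n^*Y_\theta^\circ\|=\theta\|W_n(K_0+K_1)\|$, and by the spectral theorem
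$$
\|W_nK_0\|^2=T^2\iint(u+u')^2\operatorname{sinc}^2\frac{\pi n(u-u')}{c}\;\nu(du)\,\nu(du').
$$

For $n\ge1$, divide $[-2c,2c]$ into $8n$ equal intervals and intersect each with $\{|u|\ge c_0/2\}$. If $u$ and $u'$ lie in the same piece, the integrand is at least $4c_0^2/\pi^2$. By (14) and the Cauchy-Schwarz inequality, the squares of the masses of the pieces add up to at least $1/(32n)$. Therefore
$$
\|W_nK_0\|^2\ge\frac{T^2c_0^2}{8\pi^2n}. \tag{24}
$$
This is not summable in $n$, whether or not the sound has a sharp velocity.

Since $\|W_n\|\le1$, we have $\|W_n(K_0+K_1)\|^2\ge\frac12\|W_nK_0\|^2-\|K_1\|^2$. Bessel's inequality for $n=1,\dots,m$, together with (19) and (24), now yields
$$
\lim\kappa_N(N/c)\ \ge\ \kappa_0\sum_{n=1}^m\frac1n-\frac{m\,\|K_1\|^2}{2cT^2}. \tag{25}
$$
Adding $2m/\tau$ times (23) to (25) eliminates $K_1$. This completes the proof of (5) and (6).

The divergence is not caused by fluctuations of the total energy and length. Both are conserved, so (4) is an average of nonnegative microcanonical conductivities at zero total momentum. The event that the energy or length per site deviates from its mean by more than $N^{-1/4}$ has probability smaller than any power of $N$. By the Cauchy-Schwarz inequality, it contributes $o(1)$ to (4) for $t\le N^2$, and in (6) we may assume $t_N\le N^2$. Thus (6) also holds along some sequence of microcanonical ensembles with the prescribed limiting densities.

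The result also constrains the infinite chain, whose Green-Kubo integral is
$$
\kappa_\infty(t)=\frac1{T^2}\int_0^t\Big(1-\frac{t'}t\Big)\sum_x\langle j_x(t')j_0(0)\rangle\,dt'.
$$
*Either $\kappa_\infty$ is unbounded, or there is an $\varepsilon>0$ such that*
$$
\liminf_{N\to\infty}\kappa_N(\tau N/c)\ge\varepsilon\tau\qquad\text{for all integers }\tau\ge1. \tag{26}
$$
In the second case, the time-averaged current correlation per site stays above a constant times $1/N$ for arbitrarily many round trips of the sound.

To prove this, note that $\hat p_0$ is conserved, centred and independent of the internal motion. Hence $\|Y_s^\circ\|\le\|Y_s\|$. Equation (15) with $n=0$ then gives $\kappa_N(t)\le\kappa_\infty(t)+o(1)$, uniformly for $t\le N/(4v)$. The triangle inequality gives $\kappa_N(lt)\le l\,\kappa_N(t)$ for integer $l$. If $\kappa_\infty$ is bounded, $\kappa_N^*(N/c)$ is therefore bounded by some $M$. Choosing $m$ with $\kappa_0\ln(m+1)\ge M+\kappa_0$ in (5) gives (26) with $\varepsilon=\kappa_0/(2m)$.

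The usual ergodic hypothesis selects the first case. If $\mathcal Q$ is spanned by length, momentum and energy, then $K_1=0$, because $J^\circ$ is orthogonal to all functions of their totals. Inequality (25) for large $m$ then contradicts the boundedness of $\kappa_N^*(N/c)$.

In conclusion, the heat current of a deterministic ring satisfying (2) never has a Green-Kubo integral that stays bounded, uniformly in $N$, over all fixed multiples of the sound traversal time. This gives a rigorous form to the long-wave mechanism proposed in [3,4], and it holds however chaotic the dynamics may be.

Several questions remain open. The proof gives no rate of divergence in $N$, and it does not decide between the two cases above. It concerns the equilibrium ring and not the chain between thermostats. It covers every truncation of the FPU-$\beta$ potential, with a constant $\kappa_0$ that has a positive limit as $r_*\to\infty$. It does not cover the untruncated quartic potential, for which the propagation bound (8) is not available.

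&nbsp;

[1] E. Fermi, J. Pasta and S. Ulam, Los Alamos Report LA-1940 (1955).

[2] S. Lepri, R. Livi and A. Politi, Phys. Rev. Lett. **78**, 1896 (1997).

[3] A. Fillipov, B. Hu, B. Li and A. Zeltser, *Energy transport and correlation between two attractors connected by Fermi-Pasta-Ulam chain*, preprint HKBU-CNS-9731 (arXiv, February 1998).

[4] S. Lepri, R. Livi and A. Politi, Europhys. Lett. **43**, 271 (1998).

[5] O. Narayan and S. Ramaswamy, Phys. Rev. Lett. **89**, 200601 (2002).

[6] H. van Beijeren, Phys. Rev. Lett. **108**, 180601 (2012); H. Spohn, J. Stat. Phys. **154**, 1191 (2014).

[7] S. Lepri, R. Livi and A. Politi, arXiv:2602.15512.

[8] K. N. M. Sharma, S. Mossa, J.-L. Barrat and M. Holzmann, arXiv:2610.09936.

[9] G. Basile, C. Bernardin and S. Olla, Phys. Rev. Lett. **96**, 204303 (2006).

[10] J. Lukkarinen and H. Spohn, Commun. Pure Appl. Math. **61**, 1753 (2008).

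[11] T. Prosen and D. K. Campbell, Phys. Rev. Lett. **84**, 2857 (2000).

[12] T. Prosen, Phys. Rev. E **89**, 012142 (2014).

[13] M. Medenjak, J. De Nardis and T. Yoshimura, SciPost Phys. **9**, 075 (2020).

[14] B. Doyon, J. Stat. Phys. **186**, 25 (2022), arXiv:1912.01551.

[15] D. Bakry, I. Gentil and M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators* (Springer, 2014), Chapter 4.

[16] E. H. Lieb and D. W. Robinson, Commun. Math. Phys. **28**, 251 (1972); C. Marchioro, A. Pellegrinotti, M. Pulvirenti and L. Triolo, J. Stat. Phys. **19**, 499 (1978).

[17] H. Spohn, *Large Scale Dynamics of Interacting Particles* (Springer, 1991).

[18] B. Doyon, Commun. Math. Phys. **391**, 293 (2022).

[19] P. Mazur, Physica **43**, 533 (1969).
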